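# Parallel Sampling from Parallel Counting for Bipartite Perfect Matchings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The usual way to turn a counting algorithm into a sampling algorithm decides one edge after another. This article gives a parallel replacement for that procedure for perfect matchings of weighted bipartite graphs. One round of estimates, each correct to within a polynomial factor, suffices to generate an almost exactly distributed perfect matching in polylogarithmic time on polynomially many processors. It follows that three tasks are equivalent under RNC reductions: approximating the permanent within a factor exp(n^{1−δ}), approximating it within 1+ε, and sampling bipartite perfect matchings. It also follows that perfect matchings of bipartite graphs on surfaces of logarithmic genus can be sampled in RNC. The algorithm rescales the weights and then repeatedly superimposes two partial matchings and exchanges pieces of them. Its analysis rests on an entropy inequality for this exchange that holds on every graph.

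## 1. Introduction

### 1.1 Background

Let G be a simple graph on n vertices with positive rational edge weights. The weight w(M) of a matching is the product of the weights of its edges. Write Z(G) for the total weight of the perfect matchings, and Z(u,v) for Z(G−u−v). A *random perfect matching* is one chosen with probability w(M)/Z(G). For bipartite G, the number Z(G) is a permanent.

Jerrum, Valiant and Vazirani [JVV] showed that for self-reducible problems approximate counting and approximate sampling are equivalent in polynomial time. Sinclair and Jerrum [SJ] showed that very rough counts are already enough. Both reductions are sequential.

The parallel situation has been less satisfactory. One can *find* a perfect matching in RNC [MVV], but the matching found does not have the desired distribution. Teng [T] gave evidence that the standard Markov chains cannot be simulated in parallel. Anari, Hu, Saberi and Schild [AHSS] asked whether problems that can be counted in parallel can also be sampled in parallel, and named planar perfect matchings as an open case. No general reduction exists: Anari, Gao and Rubinstein [AGR] proved that an arbitrary distribution on n coordinates can require about n^{1/3} rounds of polynomially many counting queries.

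I will show that for bipartite perfect matchings one round is enough, and that the answers need not be accurate. Say that an algorithm is *fast in the parameter B* if it runs in time (log B)^{O(1)} on B^{O(1)} processors. The letter s denotes the bit length of the input. Distances between distributions are total variation distances.

**Theorem 1.** *Suppose we are given a weighted bipartite graph G that has a perfect matching, an integer K ≥ 1, a number ε ∈ (0,1/2), and, for all u and v on opposite sides, a number z(u,v) with*

$$Z(u,v)/K\le z(u,v)\le K\,Z(u,v).$$

*There are randomized algorithms, fast in sK/ε, that*

*(a) output a matching whose law is within ε of the law of a random perfect matching;*

*(b) estimate Z(G) within a factor 1±ε, with probability at least 3/4.*

**Theorem 2.** *Let 𝒞 be a class of bipartite graphs closed under vertex deletion and disjoint union, for instance the class of all bipartite graphs. For weighted graphs in 𝒞 the following are equivalent.*

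1. *For some δ > 0, Z(G) can be estimated within a factor exp(n^{1−δ}) by a randomized algorithm fast in s.*
2. *Z(G) can be estimated within a factor 1±ε by a randomized algorithm fast in s/ε.*
3. *A random perfect matching, when one exists, can be generated with error ε by an algorithm fast in s/ε.*

**Corollary 3.** *A random perfect matching of a weighted bipartite graph, given with an embedding in an orientable surface of genus O(log n), can be generated with error ε by an algorithm fast in s/ε.*

These results answer the question of [AHSS] for bipartite perfect matchings. They fall short of the whole planar question, since I do not handle non-bipartite planar graphs. Nor do they show that the permanent can be approximated in RNC.

### 1.2 Two examples

The algorithm has two ingredients, and each can be seen on a path.

The first ingredient combines two partial matchings. On the path with vertices 1,…,6, take M = {12, 34, 56} and M′ = {23, 56}. Their superposition consists of the path 1234 and the doubled edge 56. We put random marks on the vertices that M′ leaves uncovered, here 1 and 4. The new matching copies M on every component containing a mark, and copies M′ elsewhere. So if 1 or 4 is marked, the edge 23 is replaced by 12 and 34.

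The second ingredient is a change of weights. Take the path u₁v₁u₂v₂…u_Nv_N, with weight 1 on each edge u_iv_i and weight 2 on each edge v_iu_{i+1}. Then Z(G) = 1 but Z(u₁,v_N) = 2^{N−1}. A method that tolerates a few uncovered vertices will therefore almost never produce the perfect matching.

Now multiply the weights at v_j by 2^j−1, and divide the weights at u_i by 2^{i+1}−3. This does not change the law of a random perfect matching. All weights are now at most 1, and every ratio Z(u,v)/Z(G) is at most 2. I will show that rough counts give such a rescaling for every bipartite graph.

### 1.3 Comparison with earlier work

The best general reduction I know uses about n^{1/2} rounds of exact counting [A+], improving the n^{2/3} of [AGR]. Combined with separators, it gives parallel time about n^{1/4} on planar graphs.

For partial matchings at a fixed activity, Harris, Kolmogorov, Liu, Yin and Zhang [HKLYZ] obtain polylogarithmic time when the maximum degree Δ is bounded. Miao and Yin [MY] obtain time Õ(min{Δ, m^{1/3}, n^{1/2}}) with nearly linear work on graphs with m edges. Proposition 5 below gives polylogarithmic time for all degrees and all polynomially bounded activities, at the price of much more work.

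Several ideas used here come from elsewhere.

- Exchanging paths and cycles between two superimposed matchings is classical. It drives the analysis in [JS], and it gives the bilinear identities in [Kuo] and [P, §6].
- Rabinovich, Sinclair and Wigderson [RSW] used such exchanges as a dynamics on populations of matchings. Caputo and Sinclair [CS] studied entropy decay under recombination.
- Several matchings at neighboring parameter values also appear in the recent sequential approximation scheme for general graphs [O, LM].
- Inequalities like Lemma 7 appear in [BSVV].
- Lemma 6 uses Burkholder's method of special concave functions, together with the fact, familiar from communication complexity, that the outcomes of a two-party protocol are rectangles.

### 1.4 Overview

Sections 2 and 3 describe the algorithms. Sections 4 through 6 prove them correct. Section 7 deduces Theorem 2 and Corollary 3, and Section 8 lists what remains open.

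## 2. Removing monomers: the algorithm

In this section G need not be bipartite. A *monomer* of a matching is a vertex that it leaves uncovered. For an *activity* a > 0, let μ_a be the law on all matchings given by

$$\mu_a(M)=\frac{w(M)\,a^{\,n-2|M|}}{Z_a},$$

where Z_a is the normalizing constant. When a is large this law is easy to sample. Our task is to lower a.

Let a < b, and let M and M′ be matchings. Their **(a,b)-crossover** Y is formed as follows.

1. Mark each monomer of M′ independently with probability 1 − a/b.
2. Split the vertices into the connected components of M ∪ M′.
3. Let Y agree with M on the components that contain a marked vertex, and with M′ on the others.

The components are paths, cycles and doubled edges, so pointer jumping finds them in time O(log n). The edge weights play no part in this step.

Write D(ρ‖ν) for relative entropy. A random matching may stand for its law.

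**Proposition 4.** *There is an absolute constant c > 0 with the following property. If a < b ≤ (1+c)a, and M and M′ are independent random matchings with arbitrary laws, then their (a,b)-crossover satisfies*

$$D(Y\|\mu_a)\le \tfrac34\,D(M\|\mu_a)+\tfrac54\,D(M'\|\mu_b).$$

Fix a rational c of this kind. Suppose that all weights are at most 1 and that we want to sample μ_λ. Let L ≥ 0 be the least integer with λ(1+c)^L ≥ 2n, and put λ_j = λ(1+c)^{L−j} for 0 ≤ j ≤ L.

A *trial* includes each edge e independently with probability w_e/(λ₀²+w_e). It *succeeds* if the result is a matching. Define random matchings X(j,k) recursively:

- X(j,0) is the empty matching.
- X(0,k) is the first success among k trials, or the empty matching if all of them fail.
- For j,k ≥ 1, X(j,k) is the (λ_j, λ_{j−1})-crossover of independent copies of X(j,k−1) and X(j−1,k−1).

The algorithm outputs X(L,k) for a logarithmically large k. The recursion is a binary tree of depth at most k, and it is evaluated one level at a time.

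**Proposition 5.** *Let all weights be at most 1. Algorithms that are fast in s(1+1/λ)/ε can sample μ_λ with error ε, and can estimate Z_λ within a factor 1±ε with probability at least 3/4.*

## 3. Rescaling the weights: the algorithm

Now let G be as in Theorem 1. Use the letter u for vertices on the left and v for vertices on the right. Compute

$$\hat\psi(v)=\sum_u z(u,v),\qquad \hat\chi(u)=\sum_{v\sim u}w_{uv}\,\hat\psi(v),\qquad \tilde w_{uv}=\frac{w_{uv}\,\hat\psi(v)}{\hat\chi(u)}. \tag{1}$$

All these numbers are positive, because G has a perfect matching. Moreover w̃ ≤ 1.

Run the algorithm of Section 2 with the weights w̃ and the activity λ = ε/(4nK). We will see that it almost always returns a perfect matching, with almost the right law.

## 4. The crossover inequality: the proof

We prove a slightly more general statement by induction. For vertex sets W ⊆ U, let Ω be the set of matchings of G[U] that cover W, and assume it is nonempty. Let ν and μ be the laws on Ω with activities a and b. The crossover, performed in G[U], takes two members of Ω to a member of Ω.

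The claim is that Proposition 4 holds with ν and μ in place of μ_a and μ_b. The induction is on |U∖W|. If U = W, then ν = μ and there are no marks. So Y = M′ and the claim holds.

Otherwise fix v ∈ U∖W, and put R = (b/a)².

### 4.1 Exploring from one vertex

To a pair (M,M′) ∈ Ω×Ω attach an *outcome* σ as follows.

- If both matchings cover v, then σ = ∗.
- Otherwise the component of v in M ∪ M′ is a path with an end at v, possibly a single vertex. Then σ is this path, together with the information of which matching owns each edge.

The pairs with outcome σ form a rectangle A_σ × B_σ. For σ = ∗, both factors are the event that v is covered. For a path, A_σ prescribes the first matching on the vertices of the path, and B_σ prescribes the second.

Conditioning on A_σ or on B_σ leaves the same smaller instance. It is (U, W∪{v}) when σ = ∗, and otherwise it is obtained by deleting the vertices of the path. In both cases |U∖W| decreases. Write ν_σ and μ_σ for the two laws of the smaller instance.

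Let σ̄ be the outcome with the two matchings interchanged, so that A_σ̄ = B_σ. Let

$$P(\sigma)=\nu(A_\sigma)\,\mu(B_\sigma).$$

Suppose that the path σ contains i monomers of the first matching and j monomers of the second. Then i + j = 2, and P(σ) is a^i b^j times a factor that is the same for σ and σ̄. Hence

$$R^{-1}\le P(\bar\sigma)/P(\sigma)\le R. \tag{2}$$

Call the outcome *clean* if its path contains no marked vertex. The outcome ∗ is always clean. Given σ, the probability of being clean is r(σ) = (a/b)^j, with r(∗) = 1. The same formula for P gives

$$P(\sigma)\,r(\sigma)=P(\bar\sigma)\,r(\bar\sigma),\qquad r(\sigma)\ge R^{-1}. \tag{3}$$

Both (2) and (3) are trivial for σ = ∗.

### 4.2 A strengthening of the Cauchy–Schwarz inequality

The next lemma says that a function of the first matching and a function of the second cannot look alike along the explored path, unless both are nearly constant.

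**Lemma 6.** *There is an absolute constant R₀ ∈ (1,2] such that the following holds whenever R ≤ R₀. Let ρ and π be probability measures on Ω, and put*

$$x(\sigma)=\frac{\rho(A_\sigma)}{\nu(A_\sigma)},\qquad y(\sigma)=\frac{\pi(B_\sigma)}{\nu(B_\sigma)}.$$

*Then*

$$E_P\,(xy)^{2/3}\le (E_P\,y)^{2/3}.$$

*Proof.* By continuity we may assume that ρ and π have full support.

The outcome can be found by asking questions, each addressed to one of the two matchings. First ask each matching whether it covers v. If exactly one does, follow the path from v, asking the two matchings alternately which edge, if any, covers the current vertex.

This gives a finite tree whose nodes are rectangles A×B and whose leaves are the rectangles A_σ×B_σ. At each internal node, either A is split or B is split. Descend the tree at random according to ν×μ. To a node attach the numbers

$$x=\frac{\rho(A)}{\nu(A)},\quad y=\frac{\pi(B)}{\nu(B)},\quad t=\frac{\mu(A)\,\nu(B)}{\nu(A)\,\mu(B)},\quad p=yt,\quad m=E_P[\,y(\sigma)\mid A\times B\,].$$

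The numbers x, t and p are the likelihood ratios of ρ×μ, μ×ν and μ×π with respect to ν×μ. So x, t, p and m are all martingales. When A is split, y = p/t does not change. When B is split, x does not change.

At a leaf we have m = y, and t ∈ I := [R⁻¹,R] by (2). By averaging, the vector (x,t,m,p) lies at every node in the convex set

$$\mathcal D=\{x,m,p>0,\ \ t\in I,\ \ R^{-1}p\le m\le Rp\}.$$

On 𝒟 define

$$\ell=\log\frac{mt}{p},\qquad \varphi(t)=1+11(t-1)^2,\qquad F=(xm)^{2/3}e^{-\ell^2\varphi(t)}.$$

At a leaf ℓ = 0, so F = (xy)^{2/3}. At the root x = 1, so F ≤ (E_P y)^{2/3}. It therefore suffices to show that F is a supermartingale. By Jensen's inequality, this holds if F is concave along those lines in 𝒟 on which p/t is constant, and along those on which x is constant.

Differentiate along a line, and write

$$\xi=\dot x/x,\quad \tau=\dot t/t,\quad \alpha=\dot m/m,\quad \kappa=\dot\ell,\quad \zeta=\ell\tau .$$

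Then ṗ/p = α + τ − κ, and so

$$\ddot\ell=(\alpha+\tau-\kappa)^2-\alpha^2-\tau^2=\kappa^2-2\kappa\alpha+2(\alpha-\kappa)\tau .$$

It follows that

$$(\log F)^{\cdot}=\tfrac23(\xi+\alpha)-2\varphi\,\ell\kappa-t\varphi'\,\ell\zeta,$$

$$(\log F)^{\cdot\cdot}=-\tfrac23(\xi^2+\alpha^2)-2\varphi\kappa^2-2\varphi\big(\ell\kappa^2-2\ell\kappa\alpha+2(\alpha-\kappa)\zeta\big)-4t\varphi'\kappa\zeta-22t^2\zeta^2 .$$

Thus F̈/F is a quadratic form in (ξ,α,κ,ζ) whose coefficients are continuous functions of (ℓ,t) alone. At (ℓ,t) = (0,1) this form is

$$S=\tfrac49(\xi+\alpha)^2-\tfrac23(\xi^2+\alpha^2)-2\kappa^2-4(\alpha-\kappa)\zeta-22\zeta^2 .$$

There are two cases.

- If p/t is constant, then κ = α, and
$$S=-\tfrac29(\xi-2\alpha)^2-\tfrac43\alpha^2-22\zeta^2 .$$
- If x is constant, then ξ = 0, and
$$S=-\tfrac29(\alpha+9\zeta)^2-2(\kappa-\zeta)^2-2\zeta^2 .$$

So S is negative definite on each of the subspaces {κ = α} and {ξ = 0}. The same is then true of the form for all (ℓ,t) in some fixed neighborhood of (0,1). On 𝒟 we have |ℓ| ≤ 2 log R and t ∈ I, so (ℓ,t) stays in that neighborhood when R is close enough to 1. ∎

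From now on let c satisfy (1+c)² ≤ R₀.

### 4.3 The inductive step

Let M and M′ have laws ρ and ρ′, and let π be the law of Y. Define x and y as in Lemma 6, and put

$$x'(\sigma)=\frac{\rho'(B_\sigma)}{\mu(B_\sigma)},\qquad q=xx'.$$

The actual law of the outcome is Q = qP. Set

$$d=E_Q\log x,\qquad d'=E_Q\log x',$$

so that E_Q log q = d + d′.

Given σ, the two matchings are still independent. Call their conditional laws on the smaller instance ρ_σ and ρ′_σ. The chain rule gives

$$D(\rho\|\nu)=d+E_Q\,D(\rho_\sigma\|\nu_\sigma),\qquad D(\rho'\|\mu)=d'+E_Q\,D(\rho'_\sigma\|\mu_\sigma). \tag{4}$$

Now condition on σ and on whether it is clean. Then Y lies in the event C, where C = B_σ in the clean case and C = A_σ otherwise. On the smaller instance, Y is the crossover of independent matchings with laws ρ_σ and ρ′_σ.

Let π̃ be this conditional law of Y, and put η = π(C)/ν(C). Since D(π̃ ‖ π(·|C)) ≥ 0,

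$$E_{\tilde\pi}\log\frac{\pi(Y)}{\nu(Y)}\le \log\eta+D\big(\tilde\pi\,\|\,\nu(\cdot\mid C)\big).$$

By induction, the last term is at most ¾ D(ρ_σ‖ν_σ) + (5/4) D(ρ′_σ‖μ_σ). Take expectations and compare with (4). What remains to be proved is

$$E\log\eta\le\tfrac34\,d+\tfrac54\,d'. \tag{5}$$

Let P̂ be the joint law of the outcome and its cleanness when the outcome has law P. The actual joint law is qP̂, because the marks are fresh coins. Put h(σ) = π(A_σ)/ν(A_σ), so that y(σ) = h(σ̄). By (3),

$$E_{\hat P}\,\eta=\sum_\sigma P(\sigma)\big[(1-r(\sigma))h(\sigma)+r(\sigma)h(\bar\sigma)\big]=\sum_\sigma P(\sigma)h(\sigma)=\sum_\sigma\pi(A_\sigma)\mu(B_\sigma)=1 .$$

Let J(q,η) = q log(q/η) − q + η, which is nonnegative. Both q and η have mean 1 under P̂. Keeping only the clean outcomes, and using r ≥ 1/2, we get

$$d+d'-E\log\eta=E_{\hat P}\,J(q,\eta)\ge\tfrac12\,E_P\,J(q,y). \tag{6}$$

Write m₀ = E_P y. Since m₀ − 1 ≥ log m₀,

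$$E_P\,J(q,y)\ge d+d'-E_Q\log(y/m_0). \tag{7}$$

On the other hand, Jensen's inequality and Lemma 6 give

$$E_Q\log\frac{(xy/m_0)^{2/3}}{q}\le\log E_P\,(xy/m_0)^{2/3}\le0 .$$

This says that E_Q log(y/m₀) ≤ d/2 + 3d′/2. By (7), the right side of (6) is therefore at least (d − d′)/4. That proves (5), and with it Proposition 4. ∎

## 5. Removing monomers: the proof

Put D₀ = n² log(1+λ⁻²). For every a ≥ λ, the empty matching satisfies

$$D(\emptyset\,\|\,\mu_a)=\log(Z_a/a^n)\le\sum_e\log(1+w_e/a^2)\le D_0 .$$

Let e(j,k) = D(X(j,k) ‖ μ_{λ_j}). I claim that

$$e(j,k)\le 10^{\,j}\,(7/8)^k D_0. \tag{8}$$

For k = 0 this has just been shown.

For j = 0, note that a successful trial has law exactly μ_{λ₀}. A trial fails with probability at most n²/λ₀² ≤ 1/4. Convexity of relative entropy then gives e(0,k) ≤ 4^{−k}D₀.

In all other cases Proposition 4 gives

$$e(j,k)\le\tfrac34\,e(j,k-1)+\tfrac54\,e(j-1,k-1).$$

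Since 3/4 + (5/4)/10 = 7/8, the claim follows by induction on k.

Let B = s(1+1/λ)/ε. Then L = O(log B). By (8) and Pinsker's inequality, some k = O(log B) puts X(L,k) within ε/2 of μ_λ.

The recursion tree has fewer than 2^{k+1} = B^{O(1)} nodes. Each of its levels of crossovers takes time O(log n). The algorithm tosses B^{O(1)} coins in all. Rounding their biases to O(log B) binary digits therefore changes the output law by at most ε/2. The rounded biases come from rational arithmetic, which is in NC. This proves the sampling half of Proposition 5.

The counting half is the standard telescoping product. Put a_i = λ(1+1/n)^i, and stop at the first T with a_T ≥ 10n/ε. Then 1 ≤ Z_{a_T}/a_T^n ≤ exp(ε²/100), and

$$\frac{Z_{a_{i+1}}}{Z_{a_i}}=E_{\mu_{a_i}}\,(1+1/n)^{\#\text{monomers}} .$$

The random variable on the right lies between 1 and e. So polynomially many approximate samples estimate each ratio within a factor 1 ± ε/(10T), with failure probability at most 1/(4T). The activities are known in advance, so all the samples can be drawn at once. ∎

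## 6. Rescaling the weights: the proof

Let G be bipartite, and write Z = Z(G). The exact versions of the quantities in (1) are

$$\psi(v)=\sum_uZ(u,v),\qquad \chi(u)=\sum_{v\sim u}w_{uv}\,\psi(v).$$

**Lemma 7.** *For all u on the left and v on the right, χ(u) Z(u,v) ≤ 2Z ψ(v).*

*Proof.* It is enough to show, for each left vertex u₀, that

$$\sum_{v_1\sim u}w_{uv_1}\,Z(u_0,v_1)\,Z(u,v)\le 2\,Z\cdot Z(u_0,v),$$

and then to sum over u₀.

A term on the left consists of an edge uv₁, a perfect matching M₁ of G−u₀−v₁, and a perfect matching M₂ of G−u−v. Superimpose the three. In the resulting multiset H of edges, u₀ and v have degree 1 and every other vertex has degree 2.

Because G is bipartite, H consists of a path of odd length from u₀ to v, some doubled edges, and some number j of even cycles of length at least 4. So H splits in exactly 2^j ways into a perfect matching of G and a perfect matching of G−u₀−v.

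Now count the terms on the left that give H. There are at most two choices for the edge uv₁. Once it is removed, M₁ and M₂ alternate along what is left. They are determined on each path, because we know which of them omits each end. There are two choices on each remaining cycle.

So at most 2·2^j terms give H, and all of them have the same weight as H. ∎

**Lemma 8.** *Suppose Z(u,v) ≤ ΓZ for all u and v on opposite sides. Then Z ≤ Z_λ ≤ Z·exp(n²Γλ²).*

*Proof.* If G−S has a perfect matching, then S has the same number j of vertices on each side. Suppose j ≥ 1, and fix a left vertex u ∈ S.

Superimpose a perfect matching of G−S and a perfect matching of G. The component of u is a path whose first and last edges belong to the second matching. It therefore ends at a right vertex v ∈ S. Exchanging the two matchings along this path preserves the product of their weights, and it can be undone. Hence

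$$Z(G-S)\,Z\le\sum_{v}Z(u,v)\,Z\big(G-(S\setminus\{u,v\})\big),$$

where v runs over the right vertices of S.

By induction, Z(G−S) ≤ j! Γ^j Z. There are at most (n^j/j!)² such sets S. Multiply by λ^{2j} and sum over j. ∎

*Proof of Theorem 1.* Use tildes for quantities computed with the weights (1). Passing from w to w̃ multiplies the weight of every perfect matching by the same known number, namely ∏ψ̂(v) / ∏χ̂(u). So the law of a random perfect matching is unchanged.

We have χ̂ ≤ Kχ and ψ̂ ≥ ψ/K. Lemma 7 then gives

$$\frac{\tilde Z(u,v)}{\tilde Z}=\frac{Z(u,v)}{Z}\cdot\frac{\hat\chi(u)}{\hat\psi(v)}\le 2K^2 .$$

With λ = ε/(4nK), Lemma 8 gives

$$\tilde Z\le\tilde Z_\lambda\le e^{\varepsilon^2/8}\,\tilde Z .$$

Thus a matching with law μ̃_λ is perfect with probability at least 1 − ε²/8. Conditioned on being perfect, it has exactly the desired law.

The weights (1) are at most 1, have polynomial bit length, and can be computed in NC. Proposition 5, applied with error ε/4, now gives both (a) and (b). ∎

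## 7. Permanents and graphs on surfaces

*Proof of Theorem 2.* Statement 2 clearly implies statement 1.

Assume statement 1. For a graph G′ ∈ 𝒞 with at most n vertices, apply the estimator to t = ⌈n^{1/δ}⌉ disjoint copies of G′. This estimates Z(G′)^t within a factor exp((tn)^{1−δ}) ≤ e^t. A rough t-th root, which can be read off from binary lengths, estimates Z(G′) within an absolute constant factor. Taking medians of independent runs makes failure polynomially unlikely.

Do this simultaneously for G and for all the graphs G−u−v. If the estimate for G is zero, report that there is no perfect matching. Otherwise Theorem 1 applies with K constant, and it gives statements 2 and 3.

Finally assume statement 3. Use the sampler to obtain one perfect matching M₀, and output 0 if none appears. Let Z^{(t)} be the total weight of the perfect matchings after the weight of each edge of M₀ is multiplied by t. Then

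$$\frac{Z^{(t(1+1/n))}}{Z^{(t)}}=E\,(1+1/n)^{|M\cap M_0|},$$

where M is a random perfect matching for the weights at t.

Let W be the ratio of the largest original weight to the smallest. Once t ≥ 10·n!·Wⁿ/ε, the number Z^{(t)} is within a factor 1 + ε/10 of t^{n/2}w(M₀). Only polynomially many ratios separate such a t from t = 1. They can all be estimated at once, as in Section 5. This gives statement 2. ∎

*Proof of Corollary 3.* For a graph embedded in an orientable surface of genus g, the total weight of the perfect matchings is an explicit linear combination of 4^g Pfaffians [GL, Te]. Given the embedding, it can be evaluated in NC when g = O(log n) [MV].

Each graph G−u−v is embedded in the same surface as G. So all the numbers Z(u,v) can be computed exactly and simultaneously. Now apply Theorem 1 with K = 1. ∎

## 8. Last thoughts

1. Sections 2, 4 and 5 apply to all graphs, and Lemma 8 has an evident analogue for all graphs. The essential use of bipartiteness is in Lemma 7, where the multiset H could otherwise contain an odd cycle. I do not know how to sample perfect matchings of arbitrary planar graphs in RNC.

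2. By Theorem 2, a parallel approximation scheme for the permanent would follow from any RNC estimate within a factor exp(n^{1−δ}). Finding such an estimate remains open.

3. I have made no attempt to optimize the constant c, and the resulting exponent in the number of processors is large. It would be good to have a version whose work is practical, and one whose cost depends polynomially on log(1/ε).
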